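# The multiplier ideal sheaves of the Kähler–Ricci flow do not depend on the initial metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every Fano manifold, any two solutions of the Kähler–Ricci flow remain a bounded $C^0$ distance apart, at the level of normalized potentials. Hence the multiplier ideal sheaves of Phong–Sesum–Sturm are independent of the initial metric and invariant under the full automorphism group. We also prove that the $H$-functional converges at the rate $(\log t)^2/t^2$, and that the potentials are bounded, grow logarithmically, or grow linearly. The limit of the flow is allowed to be singular.

## 1. Introduction

Let $X$ be a Fano manifold of dimension $n\ge2$ and $\omega\in2\pi c_1(X)$ a Kähler form. Let $\mathcal H$ be the set of smooth $\phi$ with $\omega_\phi=\omega+i\partial\bar\partial\phi>0$, and let $\nu_\phi$ be the probability measure proportional to $\omega_\phi^n$. The Ricci potential $f_\phi$ satisfies $\mathrm{Ric}\,\omega_\phi-\omega_\phi=i\partial\bar\partial f_\phi$ and is normalized so that $\mu_\phi=e^{f_\phi}\nu_\phi$ has mass one. The Kähler–Ricci flow is
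$$\dot\phi_t=-f_{\phi_t},\qquad t\ge0. \tag{1.1}$$
Put $H(\phi)=\int f_\phi\,d\mu_\phi\ge0$ and $h=\inf_{\mathcal H}H$. It is known that $h=0$ if and only if $X$ is K-semistable [CSW, DS].

When $\phi_0=0$, we write $\varphi_t=\phi_t+c(t)$ for the potential normalized as in [PSS]. It satisfies
$$C^{-1}\nu_{\phi_t}\le e^{-\varphi_t}\nu_0\le C\nu_{\phi_t}. \tag{1.2}$$

### Previous results

Phong, Sesum and Sturm [PSS] proved the following.

1. If $\sup_t\int e^{-p\varphi_t}d\nu_0<\infty$ for some $p>1$, the flow subconverges to a Kähler–Einstein metric.
2. If there is no such metric, the flow produces proper multiplier ideal sheaves $\mathcal J(p\psi)$ for $p>1$. They are invariant under any compact group of automorphisms that preserves the initial metric.

The main later advances are these.

- Rubinstein [R] extended (2) to $p>n/(n+1)$. Sano [Sa] studied the sheaves on toric manifolds with large symmetry. Darvas–He [DH] attached geodesic rays to divergent flows.
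- The flow converges to a soliton on a possibly singular variety $Y$, obtained from $X$ by a two-step degeneration [CW, CSW]. The first step minimizes an algebraic functional [DS]. That step and $Y$ are independent of the initial metric [HL, BLXZ]. This determines the potentials up to $o(t)$.
- Polynomial convergence rates are known when $Y$ is smooth [SW, TZZ].
- For K-semistable $X$, Lam [La] showed that the flow stays a bounded Mabuchi distance from the gradient flow of the convex Ding functional. This bounds the Mabuchi distance between two flows in that case. When in addition $Y$ is smooth, he found the complete iterated-logarithm asymptotics.

### New results

**Theorem A.** On any Fano manifold, any two solutions $\phi_t,\phi'_t$ of (1.1) satisfy
$$\sup_{t\ge0}\ \operatorname{osc}_X(\phi_t-\phi'_t)<\infty .$$

**Theorem B.** Every solution satisfies $H(\phi_t)-h\le C(\log t)^2/t^2$ for $t\ge2$.

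**Theorem C.** Let $\phi_0=0$ and $p>1$. Let $Q(t)$ denote either $\operatorname{osc}\varphi_t$ or $\log\int e^{-p\varphi_t}d\nu_0$. There are $c,C>0$ such that, for all large $t$:

- (a) $Q(t)\le C$ if $X$ is Kähler–Einstein;
- (b) $c\log t\le Q(t)\le C\log t$ if $X$ is K-semistable but not Kähler–Einstein;
- (c) $ct\le Q(t)\le Ct$ if $X$ is K-unstable.

In case (b), $\limsup t^2H(\phi_t)>0$. So the power of $t$ in Theorem B is optimal.

Thus the hypothesis of (1) can be weakened to
$$\liminf_{t\to\infty}\ \frac{\log\int e^{-p\varphi_t}d\nu_0}{\log t}=0,$$
and the scale $\log t$ is sharp. Statement (2) is strengthened as follows.

**Corollary D.** Suppose $X$ is not Kähler–Einstein. Let $t_j\to\infty$ be any sequence such that $\phi_{t_j}-\sup\phi_{t_j}$ converges in $L^1$, and let $\psi$ be the limit.

- (a) For any other solution $\phi'$, every $L^1$ limit point of $\phi'_{t_j}-\sup\phi'_{t_j}$ equals $\psi+O(1)$. So it has the same multiplier ideal sheaves.
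- (b) For every $p>0$, the sheaf $\mathcal J(p\psi)$ is invariant under all of $\mathrm{Aut}(X)$.
- (c) For $p\ge n/(n+1)$ it is proper, and $H^k(X,K_X^{-\lfloor p\rfloor}\otimes\mathcal J(p\psi))=0$ for $k\ge1$.
- (d) Suppose $X$ has a Kähler–Ricci soliton, evolving by automorphisms $\tau_t$, and let $-rK_X$ be very ample. Then $\psi=\frac1r\log\sum|s_\alpha|^2+O(1)$, where $(s_\alpha)$ is a basis of the top eigenspace of $\tau_1^*$ on $H^0(X,-rK_X)$. In particular the sheaves are then also independent of $(t_j)$.

The principal new cases are Theorem A for K-unstable $X$, and Theorems B and C(b) for singular $Y$. Singular $Y$ occurs in case (b) already for the K-semistable threefold in family 2.26 [A+]. Theorem C(a), (c) and Corollary D(c) are essentially known, and for smooth $Y$ Lam's asymptotics are finer than C(b). I do not prove that the logarithm in Theorem B can be removed, or that the sheaves are always independent of $(t_j)$.

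The proof has three steps. Section 2 reduces Theorem A to a decay rate for $H$. Section 3 shows that $H$ decays when an almost minimizer is nearby. Section 4 constructs $\varepsilon$-minimizers within distance $C\log(1/\varepsilon)$ of every point of the flow.

## 2. The linearized flow

Write $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$ and $\langle\nabla v,\nabla w\rangle=\mathrm{Re}\,g^{i\bar j}v_iw_{\bar j}$. Set
$$u(t)=H(\phi_t)-h,\qquad q(x)=e^x-1-x,\qquad L(\phi)=-\log\int e^{-\phi}d\mu_0 .$$
Then $\mu_\phi=e^{L(\phi)-\phi}\mu_0$. Along the flow, $\dot L=-H$ and $\dot\mu=(f-H)\mu$.

Perelman's estimates [ST] give a constant $P$ with $|f|+|\nabla f|+|\Delta f|\le P$. The Sobolev constant is also uniformly bounded [Z]. By Moser iteration, solutions of $\dot b=\Delta b$ along the flow satisfy
$$\|b_{t+1}\|_\infty\le C\|b_t\|_{L^2(\mu)}. \tag{2.1}$$
These constants, and hence those of Sections 2 and 3, are uniform as $\phi_0$ ranges over a segment in $\mathcal H$.

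By Futaki's weighted Poincaré inequality [F], the symmetric form
$$\mathcal E(v,w)=\int\langle\nabla v,\nabla w\rangle\,d\mu-\int vw\,d\mu+\int v\,d\mu\int w\,d\mu$$
is positive semidefinite. The linearization of (1.1) is
$$\dot v=\Delta v+v-\int v\,d\mu. \tag{2.2}$$

**Lemma 2.1.** We have $u'=-\mathcal E(f,f)\le0$. Every solution of (2.2) satisfies
$$\operatorname{osc}v_t\le C\operatorname{osc}v_0\cdot\exp\Big(C\int_0^t\sqrt{-u'}\Big).$$

*Proof.* Integration by parts gives $\frac d{dt}\int v\,d\mu=-\mathcal E(v,f)$. Since $f=-\dot\phi$ solves (2.2), the first claim follows.

Put $z=v-\int v\,d\mu$, $W=\int z^2d\mu$, $o=\operatorname{osc}v$ and $y=\sqrt{-u'}\le P$. Then
$$W'=2\int z(\Delta z+z)\,d\mu+\int z^2(f-H)\,d\mu=-2\mathcal E(z,z)-\mathcal E(z^2,f).$$
We have $\mathcal E(z^2,z^2)\le4o^2(\mathcal E(z,z)+W)$ and $W\le o^2$. The Cauchy–Schwarz inequality for $\mathcal E$ therefore gives
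$$W'\le-2\mathcal E(z,z)+2oy\big(\mathcal E(z,z)^{1/2}+o\big)\le Co^2y .$$
Up to a function of time, $e^{-t}v$ solves the heat equation. Hence $o(t)\le e^to(0)$, and by (2.1),
$$o(t+1)^2\le CW(t). \tag{2.3}$$
So $o(t)^2\le Co(0)^2+C\int_0^to^2y$, and Gronwall's lemma applies. ∎

## 3. A decay inequality

For bounded measurable $w$, direct computation gives
$$\int w\,d\mu_\phi+\int(e^{-w}-1)\,d\nu_\phi=-H(\phi)+\int q(-w-f_\phi)\,d\mu_\phi . \tag{3.1}$$
Let $-H_M(\phi)$ be the infimum of the left side over $|w|\le M$. Then $H_M\le H$. Unlike $H$, the functional $H_M$ is Lipschitz in the pair $(\mu_\phi,\nu_\phi)$ for the total variation norm.

Let $(\xi_s)_{0\le s\le1}$ be Chen's weak geodesic [C] from $\psi\in\mathcal H$ to $\phi\in\mathcal H$. Denote its initial and final velocities by $a$ and $b$. By the maximum principle, $|a|,|b|\le\|\phi-\psi\|_\infty$, and replacing $\psi$ by $\psi'$ changes $b$ by at most $\|\psi-\psi'\|_\infty$. Berndtsson's theorem [B1] says that $L$ is convex along bounded subgeodesics. Hence
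$$\int a\,d\mu_\psi\le L(\phi)-L(\psi)\le\int b\,d\mu_\phi . \tag{3.2}$$

We need two standard variation formulas (compare [C, Da]).

**Lemma 3.1.** Let $\chi:\mathbb R\to\mathbb R$ be smooth. Then $\int\chi(a)\,d\nu_\psi=\int\chi(b)\,d\nu_\phi$. If $\psi$ is fixed and $\phi=\phi_t$ varies smoothly, then
$$\frac d{dt}\int\chi(b_t)\,d\nu_{\phi_t}=\int\chi'(b_t)\dot\phi_t\,d\nu_{\phi_t}.$$

*Proof.* Let $\xi(s,t)$ be the $\varepsilon$-geodesic from $\psi$ to $\phi_t$, defined by
$$(\partial_s^2\xi-|\nabla\partial_s\xi|^2)\,\nu_\xi=\varepsilon\nu_0 .$$
It is smooth in $(s,t)$. It is bounded in $C^{1,\alpha}(X\times[0,1])$, uniformly in $\varepsilon$ and locally uniformly in $t$, and it converges to the weak geodesic as $\varepsilon\to0$ [C]. The maximum principle gives $|\partial_t\xi|\le\|\dot\phi_t\|_\infty$.

Put $I(s,t)=\int\chi(\partial_s\xi)\,d\nu_\xi$. Integration by parts on $X$ gives
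$$\partial_sI=\varepsilon\int\chi'(\partial_s\xi)\,d\nu_0,$$
$$\partial_tI=\partial_s\int\chi'(\partial_s\xi)\,\partial_t\xi\,d\nu_\xi-\varepsilon\int\chi''(\partial_s\xi)\,\partial_t\xi\,d\nu_0 .$$
Integrate the first identity in $s$ and the second in $(s,t)$, and let $\varepsilon\to0$. ∎

**Proposition 3.2.** Along the flow, $u(t)\to0$. With $M=P+1$, for all $\psi\in\mathcal H$, $t\ge0$ and $T>0$,
$$u(t+T)\le\frac{u(t)}{16}+C\,\frac{\operatorname{osc}(\psi-\phi_t)^2}{T^2}+\big(H_M(\psi)-h\big)_+ . \tag{3.3}$$

The first assertion is due to Dervan–Székelyhidi [DS].

*Proof.* Let $b_t$ be the final velocity of the geodesic from $\psi$ to $\phi_t$. Put $w_t=b_t/t$ and
$$B_\psi(t)=L(\phi_t)-L(\psi)+t\int(e^{-w_t}-1)\,d\nu_{\phi_t}.$$
By Lemma 3.1, the last term has derivative $\int\big((1+w+f)e^{-w}-1\big)d\nu$. Since $\int e^fd\nu=1$, we obtain
$$B_\psi'(t)=-H(\phi_t)-\int e^{-w}q(f+w)\,d\nu_{\phi_t}. \tag{3.4}$$
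From (3.1), (3.2) and the first part of Lemma 3.1,
$$-tH(\psi)\le B_\psi(t)\le-tH(\phi_t)+t\int q(-f-w)\,d\mu_{\phi_t}. \tag{3.5}$$
If $\|\phi_t-\psi\|_\infty\le Mt$, we may replace $H(\psi)$ by $H_M(\psi)$ on the left.

By (3.4) and (3.5), $\int_1^TH(\phi_t)\,dt\le B_\psi(1)+TH(\psi)$ for every $\psi$. Since $u$ is nonincreasing, $u\to0$.

To prove (3.3), translate time so that $t=0$. Add a constant to $\psi$ so that $R:=\|\psi-\phi_0\|_\infty\le\operatorname{osc}(\psi-\phi_0)$. Let $S=\theta T$, where $\theta\le\frac12$ is a small constant fixed below. If $R>S$, then (3.3) holds because $u\le P$. So assume $R\le S$.

First use the base point $\phi_0$ in place of $\psi$, and call the resulting functions $w^0_t$. We have $|w^0_t|\le P$ and $B_{\phi_0}(0^+)=0$. By (3.4) and (3.5),
$$\int_0^{2S}\!\!\int e^{-w^0}q(f+w^0)\,d\nu\,dt\le2S\,u(0).$$
On bounded intervals $q(x)$ is comparable to $x^2$. So at some time $\tau\in[S,2S]$ we have $\|f+w^0\|_{L^2}^2\le Cu(0)$.

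Now $|w_\tau-w^0_\tau|\le R/\tau\le1$. The upper bound in (3.5) gives
$$B_\psi(\tau)\le-\tau h+C\big(Su(0)+R^2/S\big).$$
Since $\|\phi_T-\psi\|_\infty\le MT$, we also have
$$-TH_M(\psi)\le B_\psi(T)\le B_\psi(\tau)-\int_\tau^TH(\phi_t)\,dt .$$
Combining these with $\int_0^\tau u\le2Su(0)$ yields
$$Tu(T)\le\int_0^Tu\le C_1\big(Su(0)+R^2/S\big)+T\big(H_M(\psi)-h\big),$$
where $C_1\ge1$ depends only on $P$. Take $\theta=1/(16C_1)$. ∎

## 4. Almost minimizers at logarithmic distance

**Proposition 4.1.** Fix a solution $\phi_t$ and $M\ge1$. There is a constant $C$ such that, for all $t\ge0$ and $0<\varepsilon\le\frac12$, some $\psi\in\mathcal H$ satisfies
$$\operatorname{osc}(\psi-\phi_t)\le C\log(1/\varepsilon),\qquad H_M(\psi)\le h+\varepsilon .$$

We will move the time-$t$ projective embedding of $X$ very close to $Y$ by a matrix of polynomial size. We then transplant onto it the metric from a much later time.

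### 4.1 Three cited results

At time $t$, give $E_k=H^0(X,-kK_X)$ the norm $\|s\|^2=k^n\int|s|^2d\nu_{\phi_t}$. Here the metric on $-K_X$ is the one defined by the volume form $\mu_{\phi_t}$. Let $\rho_k=\sum|s_\alpha|^2$ for an orthonormal basis.

**(I) Partial $C^0$ estimate at all scales.** There are $k_0$ and $C$ such that $C^{-1}\le\rho_k\le C$ for all $k\in k_0\mathbb N$ and $t\ge2$.

The upper bound follows from the Sobolev inequality. The lower bound is the theorem "Line bundle estimates" in the introduction of [CW]. That theorem applies to polarized flows on $(-2,2)$ with bounded Sobolev constant, inverse volume, Ricci potential and scalar curvature. Apply it to the flows $s\mapsto j\omega_{\phi_{t+s/j}}$, polarized by $-jK_X$, which satisfy these bounds uniformly in $j\ge1$ and $t\ge2$.

**(II) Skoda division** [Sk]. Let $s=(s_\alpha)$ be sections of a line bundle $A$, and let $F$ be a positively curved Hermitian line bundle. If $U\in H^0(K_X+(n+2)A+F)$ and the right side below is finite, then $U=\sum s_\alpha U_\alpha$ with holomorphic $U_\alpha$ and
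$$\sum_\alpha\int\frac{|U_\alpha|^2}{|s|^{2(n+1)}}\le(n+1)\int\frac{|U|^2}{|s|^{2(n+2)}} .$$

**(III) Two-step degeneration** [CSW, §§2, 3.2]. Fix a sufficiently divisible multiple $r$ of $(n+1)k_0$. Put $N+1=\dim E_r$ and $G=GL_{N+1}(\mathbb C)$. Bases of $E_r$ embed $X$ in $\mathbb P^N$. The resulting Hilbert points form a $G$-orbit $O\subset\mathbb P(V)$, where $V$ is a representation of $G$.

There exist a Hermitian matrix $\Lambda$ with centralizer $G_\Lambda$, a normal variety $Y\subset\mathbb P^N$ with Hilbert point $y$, and bases of $E_r$ with Hilbert points $x_i$, $i\in\mathbb N$, such that:

- the Gram matrix of the $i$-th basis at time $i$, and its inverse, are uniformly bounded;
- $x_i\to y$;
- the points $\bar x_i=\lim_{s\to\infty}e^{s\Lambda}x_i$ lie in a single $G_\Lambda$-orbit and converge to $y$;
- the stabilizer $S$ of $y$ in $G_\Lambda$ is reductive.

In the notation of [CSW], $x_i=\widetilde A_iC_0[X]$ and $\bar x_i=\widetilde A_i[\overline X]$, up to unitary elements of $G_\Lambda$.

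Distances in projective spaces will be chordal distances for $U(N+1)$-invariant norms.

### 4.2 Moving towards $Y$

**Lemma 4.2.** The bases in (III) can be chosen with the following property. For every $\eta>0$, all $i\ge i_0(\eta)$ and all $0<\delta\le\frac12$, there is $g\in G$ with
$$\|g\|+\|g^{-1}\|\le\delta^{-C},\qquad d(gx_i,y)\le\delta,$$
such that $gx_i$ is joined to $x_i$ by a path in $O\cap B(y,\eta)$.

*Proof.* We use the slice construction of [Do]. Write $y=[v_0]$, and let $\mathcal N$ be an $S$-invariant complement of $\mathbb Cv_0+\mathrm{Lie}(G_\Lambda)v_0$ in $V$. Identify $w\in\mathcal N$ with $[v_0+w]$. The induced action of $S$ on $\mathcal N$ is linear. The map $G_\Lambda\times\mathcal N\to\mathbb P(V)$ is a submersion near $(1,0)$. After changing the bases by elements of $G_\Lambda$ tending to $1$, we may therefore assume $\bar x_i\in\mathcal N$ for large $i$.

Let $Z$ be the intersection of the $G_\Lambda$-orbit of the $\bar x_i$ with a small ball in $\mathcal N$. By transversality, $Z$ is a manifold whose dimension at $w$ is
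$$\dim S-\dim\mathrm{Stab}_{G_\Lambda}(w)\le\dim Sw .$$
So $S$-orbits meet $Z$ in open sets. Since $Z$ is semialgebraic, it has finitely many components, and it meets only finitely many $S$-orbits. For large $i$, the orbit $S\bar x_i$ thus contains $\bar x_j$ for infinitely many $j$, and so has $0$ in its closure.

By the Hilbert–Mumford criterion, each of these finitely many orbits meets the sum $\mathcal N_\lambda^+$ of the positive weight spaces of some one-parameter subgroup $\lambda$ of $S$. The parabolic subgroup $P_\lambda$ preserves $\mathcal N_\lambda^+$, and $S=KP_\lambda$ for a maximal compact subgroup $K$. Hence $\bar x_i\in k_i\mathcal N^+_{\lambda_i}$, with $k_i\in K$ and $\lambda_i$ from a finite list. For $s\ge0$, the matrices $g_i(s)=k_i\lambda_i(e^{-s})k_i^{-1}$ satisfy
$$\|g_i(s)^{\pm1}\|\le Ce^{Cs},\qquad d(g_i(s)\bar x_i,y)\le Ce^{-s}d(\bar x_i,y).$$
Moreover, $\bar x_i$ is the top $\Lambda$-eigencomponent of $x_i$, so
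$$d(e^{s\Lambda}x_i,\bar x_i)\le Ce^{-cs}d(x_i,\bar x_i).$$

Put $s_0=\log(1/\delta)$. Follow $e^{s\Lambda}x_i$ for $0\le s\le As_0$, and then $g_i(s)e^{As_0\Lambda}x_i$ for $0\le s\le s_0$. The map $g_i(s)$ is $Ce^{Cs}$-Lipschitz on $\mathbb P(V)$. For a large fixed $A$, the second path therefore stays within $C\delta\,d(x_i,\bar x_i)$ of $g_i(s)\bar x_i$. Since $x_i,\bar x_i\to y$, the matrix $g=g_i(s_0)e^{As_0\Lambda}$ has the required properties for large $i$. ∎

### 4.3 Extending the flow metrics

For $x\in O$, let $X_x\subset\mathbb P^N$ be the corresponding copy of $X$. A *weight* on $X_x$ is a function $\Psi$ on its punctured affine cone with $\Psi(\lambda z)=\Psi(z)+\log|\lambda|^2$. This is a metric on $\mathcal O(1)\cong-rK_X$, so it determines a probability volume form $\mu_\Psi$.

Modulo constants, smooth positively curved weights correspond to elements of $\mathcal H$, with differences multiplied by $r$. We use the notation $\nu_\Psi$ and $H_M(\Psi)$ accordingly. Let $\Phi_j$ be the weight on $X_{x_j}$ given by the time-$j$ metric. By (I) and (III), uniformly in $j\ge2$,
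$$\Phi_j=\log|z|^2+O(1). \tag{4.1}$$

The next lemma is inspired by the use of Skoda division to prove Hölder estimates in [GKSS].

**Lemma 4.3.** There are constants $A_1\ge1$ and $C$ with the following property. For every $j\ge2$ and every power of two $m\ge2$, there is a log-homogeneous psh function $\Phi_{j,m}$ on $\mathbb C^{N+1}$, smooth where it is finite, such that
$$|\Phi_{j,m}(z')-\Phi_j(z)|\le C/m$$
whenever $z\ne0$ lies in the cone over $X_{x_j}$ and $|z'-z|\le m^{-A_1}|z|$.

*Proof.* We use the time-$j$ norms and Hilbert tensor products. Let $k\in k_0\mathbb N$.

For $l\ge n+2$, apply (II) to an orthonormal basis of $E_k$, with $F=-((l-n-2)k+1)K_X$. By (I) and $|f|\le P$, the multiplication map $E_k\otimes E_{(l-1)k}\to E_{lk}$ has a right inverse of norm at most $C$. For every $l\ge2$, the multiplication map itself has norm at most $C$, by Cauchy–Schwarz and the upper bound on $\rho_k$.

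Divide successively for $l=2n+2,\dots,n+2$, and then multiply together the $n+1$ factors in $E_k$. With $k=mr/(n+1)$, this gives right inverses of multiplication
$$D_m:E_{2mr}\to E_{mr}\otimes E_{mr},\qquad\|D_m\|\le C,$$
uniformly in $m$ and $j$.

Let $e_1:\mathbb C^{N+1}\to E_r^*$ be the isomorphism given by the $j$-th basis. Define recursively
$$e_{2m}(z)=D_m^*\big(e_m(z)\otimes e_m(z)\big)\in E_{2mr}^* .$$
Then $e_m$ is a homogeneous polynomial map of degree $m$. On the cone over $X_{x_j}$ it is evaluation of sections.

Scale $z$ so that $\Phi_j(z)=0$. Then $\|e_m(z)\|^2=\rho_{mr}\in[C^{-1},C]$. The numbers $d_m=\|e_m(z')-e_m(z)\|$ satisfy
$$d_1\le C|z'-z|,\qquad d_{2m}\le Cd_m(1+d_m).$$
Reaching $m$ takes $\log_2m$ steps. So if $A_1$ is large, $|z'-z|\le m^{-A_1}|z|$ implies $d_m\le\frac12\|e_m(z)\|$. Take $\Phi_{j,m}=\frac1m\log\|e_m\|^2$. ∎

### 4.4 Comparing embeddings near $Y$

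After a unitary change of coordinates, $Y$ misses $\{z_0=\dots=z_n=0\}$. The projection $\mathrm{pr}[z]=[z_0:\dots:z_n]$ is then finite on $Y$, and on $X_x$ for $x$ near $y$. Choose a nonzero homogeneous polynomial $D(z_0,\dots,z_n)$ of degree $d\ge1$ such that $Y\to\mathbb P^n$ is étale over $\{D\ne0\}$. Put
$$\Theta=\log\sum_{\alpha=0}^n|z_\alpha|^2,\qquad\ell=\tfrac1d\log|D|^2-\Theta,$$
and scale $D$ so that $\ell\le0$. Near $Y$ we have $\Theta=\log|z|^2+O(1)$. Let $\mu_x$ be the probability volume form of the weight $\Theta$ on $X_x$.

**Lemma 4.4.** There is $A_2$ such that the following holds for all large real $m$ and all $x,x'\in O$ within $m^{-A_2}$ of $y$. The Hausdorff distance between $X_x$ and $X_{x'}$ is at most $1/m$. There is a biholomorphism
$$\pi:X_{x'}\cap\{\ell>-\log m\}\to X_x\cap\{\ell>-\log m\}$$
that commutes with $\mathrm{pr}$ and moves points by at most $1/m$. Any two values of the function $\mu_{x'}/\pi^*\mu_x$ have ratio at most $1+1/m$.

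*Proof.* We first fix $m$ and prove the conclusion for $x,x'$ sufficiently close to $y$. As $x\to y$, flatness gives $X_x\to Y$ in Hausdorff distance, and smoothly near each point of $Y_{\rm reg}$. So over $\{\ell\ge-\log m\}$, both $X_x$ and $X_{x'}$ are unramified coverings whose sheets are close to those of $Y$. Let $\pi$ send a point to the unique nearest point of $X_x$ in the same fibre.

Let $J_x$ be a section of $\mathcal O(r(n+1)-1)$ on $X_x$ whose divisor is $r$ times the ramification divisor of $\mathrm{pr}$. Measure it using $\Theta$, and normalize it by $\sup|J_x|=1$. Then
$$\mu_x=\mathrm{const}\cdot|J_x|^{-2/r}\,\mathrm{pr}^*\omega_{FS}^n,$$
because both sides are smooth volume forms with the same Ricci form.

By Montel's theorem, $J_x$ subconverges on $Y_{\rm reg}$ as $x\to y$. The fibrewise maximum of $\log|J_x|^2$ is a $C\omega_{FS}$-psh function on $\mathbb P^n$ with supremum $0$. Such functions form a compact set in $L^1$, so every limit of $J_x$ is nonzero. By Hurwitz's theorem, its divisor is $r$ times the ramification divisor on $Y_{\rm reg}$. Since $Y$ is normal, this determines the limit up to a scalar. The assertion about measures follows for fixed $m$.

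All the conditions just verified are semialgebraic in $(x,x',m)$: the distance bounds, unramifiedness, uniqueness and bijectivity of the nearest-point map, and the ratio bound. For the last one, note that if $x$ comes from a basis $(s_\alpha)$, then $\mu_x$ is proportional to $(\sum_{\alpha\le n}|s_\alpha|^2)^{-1/r}$.

By the Tarski–Seidenberg theorem, the supremum of the radii at most $1$ about $y$ on which these conditions hold is a positive semialgebraic function of $m$. It therefore exceeds $m^{-A_2}$ for some $A_2$ and all large $m$. ∎

We must also control the mass outside the domain of $\pi$. The argument uses log-concavity, in the spirit of [B2].

**Lemma 4.5.** There are $\eta,C>0$ and $\gamma\in(0,1)$ with the following property. If $x$ is joined to some $x_i$, $i\ge2$, by a path in $O\cap B(y,\eta)$, then
$$\mu_x\{\ell<-s\}\le Ce^{-\gamma s}\qquad\text{for all }s\ge0. \tag{4.2}$$

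*Proof.* By (4.1), $\mu_{x_i}\le C\nu_{\Phi_i}$. By (4.1) and the Chern–Levine–Nirenberg inequality, $\int(-\ell)\,d\nu_{\Phi_i}\le C$. So we can fix $s_0>0$ such that the continuous function $\beta(x)=\mu_x\{\ell<-s_0\}$ satisfies $\beta(x_i)\le\frac18$ for all $x_i$ near $y$.

*Step 1: $\beta(x)\le\frac12$ implies (4.2).* The weights $\Theta+\max(\ell+s_0,-s)$ form a subgeodesic. By Berndtsson's theorem,
$$\Gamma(s)=\int e^{-\max(\ell+s_0,-s)/r}\,d\mu_x$$
is log-concave. We have
$$r\Gamma'(s)=e^{s/r}\mu_x\{\ell<-s_0-s\},\qquad\beta+e^{-s_0/r}(1-\beta)\le\Gamma(0)\le1 .$$
Hence $r\Gamma'(0)/\Gamma(0)\le\kappa:=(1+e^{-s_0/r})^{-1}<1$. For $s\ge0$, log-concavity gives $r\Gamma'(s)\le\kappa\Gamma(s)\le e^{\kappa s/r}$. This proves (4.2) with $\gamma=(1-\kappa)/r$.

*Step 2: a continuity argument.* Fix a large $m_1>e^{s_0}$ for which (4.2) gives $\mu_x\{\ell\le-\log m_1\}\le\frac18$. Put $\eta=m_1^{-A_2}$. Suppose that $x,x_i\in B(y,\eta)$ and $\beta(x)\le\frac12$. By Lemma 4.4,
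$$\frac{\mu_x\{-\log m_1<\ell<-s_0\}}{\mu_x\{\ell\ge-s_0\}}\le\Big(1+\frac1{m_1}\Big)\frac{\beta(x_i)}{1-\beta(x_i)}<\frac14 .$$
So $\beta(x)<\frac38$. Thus $\beta$ omits the interval $[\frac38,\frac12]$ on $O\cap B(y,\eta)$. It therefore stays below $\frac38$ along the given path, and Step 1 applies. ∎

### 4.5 Proof of Proposition 4.1

Since $|\dot\phi|\le P$, it suffices to treat integer times $t=i\ge i_0(\eta)$, with $\eta$ from Lemma 4.5.

Let $m$ be a large power of two. Put $m'=m^{A_1+1}$ and $\delta=(m')^{-A_2}$. Lemma 4.2 gives $x'=gx_i$ within $\delta$ of $y$, with $\|g^{\pm1}\|\le m^C$. Choose $j$ so large that $d(x_j,y)\le\delta$ and $H(\phi_j)\le h+1/m$.

Apply Lemma 4.4 to $x_j$ and $x'$ with parameter $m'$. Lift $\pi$ to the cones by keeping $z_0,\dots,z_n$ fixed. Lemma 4.3 and (4.1) show that, on $X_{x'}$,
$$\Phi_{j,m}=\Theta+O(1)\ \text{ everywhere},\qquad\Phi_{j,m}=\pi^*\Phi_j+O(1/m)\ \text{ on }\{\ell>-\log m'\}.$$
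Consider the smooth, positively curved weights
$$\Psi_1=\Big(1-\frac2m\Big)\pi^*\Phi_j+\frac1m(\Theta+\ell+\log m)+\frac1m\log|z|^2\quad\text{on }\{\ell>-\log m'\},$$
$$\Psi_2=\Big(1-\frac2m\Big)\Phi_{j,m}+\frac2m\log|z|^2\quad\text{on }X_{x'} .$$
They satisfy $m(\Psi_1-\Psi_2)=\ell+\log m+O(1)$.

Let $\Psi$ be their regularized maximum at scale $1/m$. It equals $\Psi_2$ near $\{\ell=-\log m'\}$, so it extends by $\Psi_2$ to a smooth, positively curved weight on $X_{x'}$. We have $\Psi=\Theta+O(1)$ everywhere. On $\Omega=\{\ell>-\frac12\log m\}$ we have $\Psi=\Psi_1$, and therefore
$$\Psi=\pi^*\Phi_j+O\Big(\frac{\log m}m\Big),\qquad\nu_\Psi\ge\Big(1-\frac2m\Big)^n\pi^*\nu_{\Phi_j}\qquad\text{on }\Omega. \tag{4.3}$$

The measures $\mu_\Psi$ and $\mu_{\Phi_j}$ are proportional to $e^{-(\Psi-\Theta)/r}\mu_{x'}$ and $e^{-(\Phi_j-\Theta)/r}\mu_{x_j}$ respectively. By Lemma 4.5 and $|f|\le P$, each of $\mu_\Psi$, $\mu_{\Phi_j}$, $\nu_{\Phi_j}$ gives mass at most $Cm^{-\gamma/2}$ to $\{\ell\le-\frac12\log m\}$. By Lemma 4.4 and (4.3), the ratio $\mu_\Psi/\pi^*\mu_{\Phi_j}$ is constant on $\Omega$ up to a factor $1+O(\log m/m)$.

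Since $\mu_\Psi,\nu_\Psi,\mu_{\Phi_j},\nu_{\Phi_j}$ all have mass one, these facts and (4.3) give
$$\|\mu_\Psi-1_\Omega\pi^*\mu_{\Phi_j}\|_{TV}+\|\nu_\Psi-1_\Omega\pi^*\nu_{\Phi_j}\|_{TV}\le Cm^{-\gamma/2}.$$
Given a function $w$ on $X_{x'}$ with $|w|\le M$, transport $w|_\Omega$ by $\pi$ and extend it by zero. The definition of $H_M$ then gives
$$H_M(\Psi)\le H_M(\Phi_j)+Cm^{-\gamma/2}\le h+C'm^{-\gamma/2}.$$

Finally, $\Psi\circ g$ is a weight on $X_{x_i}$, and
$$\Psi\circ g-\Phi_i=\log\frac{|gz|^2}{|z|^2}+O(1)=O(\log m).$$
Let $\psi$ be the corresponding potential. No constant above depends on $i$, $j$ or $m$. Taking $m$ comparable to a large multiple of $\varepsilon^{-2/\gamma}$ completes the proof. ∎

## 5. Proofs of Theorems A and B

**Proof of Theorem B.** For $t\ge2$, apply Proposition 4.1 with $\varepsilon=t^{-2}$, and then (3.3) with $T=t$. This gives
$$u(2t)\le\frac{u(t)}{16}+C\frac{(\log t)^2}{t^2}. \tag{5.1}$$
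So $U(t)=t^2u(t)/(\log t)^2$ satisfies $U(2t)\le\frac14U(t)+4C$. Since $U$ is bounded on $[2,4]$, it is bounded on $[2,\infty)$. ∎

**Proof of Theorem A.** For $\sigma\in[0,1]$, let $\phi^\sigma_t$ be the flow starting at $(1-\sigma)\phi_0+\sigma\phi'_0$. It depends smoothly on $\sigma$. By compactness of $[0,1]$, it suffices to find, for each $\sigma_0$, an $\eta>0$ such that
$$\operatorname{osc}(\phi_t^\sigma-\phi_t^{\sigma_0})\le1\quad\text{whenever }|\sigma-\sigma_0|\le\eta \tag{5.2}$$
holds for all $t\ge0$.

Suppose (5.2) holds on $[0,T]$. The constants below are independent of $T$ and $\eta$.

For $2\le t\le T$, take the almost minimizer that Proposition 4.1 provides for the fixed flow $\phi^{\sigma_0}$, with $\varepsilon=t^{-2}$. It lies within $1+C\log t$ of $\phi^\sigma_t$ in oscillation. Hence $u^\sigma=H(\phi^\sigma)-h$ satisfies (5.1) on $[2,T]$, with a uniform constant. As before, $u^\sigma(t)\le C(\log t)^2/t^2$ on $[2,T]$. By Cauchy–Schwarz,
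$$\int_t^{2t}\sqrt{-(u^\sigma)'}\le\sqrt{t\,u^\sigma(t)}\le C\,\frac{\log t}{\sqrt t}\qquad(2\le t\le T).$$
Summing over dyadic intervals gives $\int_0^T\sqrt{-(u^\sigma)'}\le C$.

Lemma 2.1, applied to $v=\partial_\sigma\phi^\sigma$, now gives $\operatorname{osc}\partial_\sigma\phi^\sigma_t\le C_2$ on $[0,T]$. So the left side of (5.2) is at most $C_2\eta$ there. Choose $\eta\le1/(2C_2)$ small enough that (5.2) holds at $t=0$. The set of $T$ for which (5.2) holds on $[0,T]$ is then nonempty, closed and open in $[0,\infty)$. ∎

## 6. Proof of Theorem C

Put $S_t=\sup\varphi_t$ and $I_t=-\int\varphi_t\,d\nu_{\phi_t}$. Rubinstein [R, §2, first and third steps] proved
$$I_t\le nS_t+C,\qquad\operatorname{osc}\varphi_t\le C(1+S_t+I_t). \tag{6.1}$$
By (1.2) and Jensen's inequality, for every $p>0$,
$$\log\int e^{-p\varphi_t}d\nu_0\ge(p-1)I_t-C. \tag{6.2}$$
For a small fixed $p=\alpha>0$, Tian's $\alpha$-invariant estimate bounds the left side by $C-\alpha S_t$. Thus $\alpha S_t\le(1-\alpha)I_t+C$, and (6.1) gives $\operatorname{osc}\varphi_t\le CI_t+C'$. Using (6.2) for the lower bound and (1.2) for the upper bound, we get, for fixed $p>1$,
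$$c\operatorname{osc}\varphi_t-C\le\log\int e^{-p\varphi_t}d\nu_0\le(p-1)\operatorname{osc}\varphi_t+C .$$
It therefore suffices to treat $Q(t)=\operatorname{osc}\phi_t$.

**Cases (a) and (c).** Case (a) follows from Theorem A by comparison with a stationary solution.

In case (c) we have $h>0$ and $L(\phi_t)\le-ht$. The Monge–Ampère energy $E$ satisfies $\dot E=-\int f\,d\nu\ge0$, so $E(\phi_t)\ge0$. Both $L$ and $E$ lie between $\inf\phi_t$ and $\sup\phi_t$. Hence $ht\le Q(t)\le2Pt$.

**Case (b), upper bound.** Here $h=0$. As in [La], we compare the flow with the gradient flow of the Ding functional.

By Theorem B, $\int_0^\infty H\,dt<\infty$, so $L(\phi_t)$ is bounded. Let $d_2$ be the Mabuchi distance. Darvas [Da, Theorem 3] proved that $\int|\phi|\,d(\nu_0+\nu_\phi)\le Cd_2(0,\phi)$. Combining this with (6.1) and $\sup\phi\le\int\phi\,d\nu_0+C$ gives
$$\|\phi_t\|_\infty\le C+Cd_2(0,\phi_t). \tag{6.3}$$

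Fix $T\ge2$. Proposition 4.1 gives $\psi$ with $\|\psi\|_\infty\le C\log T$ and $H_M(\psi)\le T^{-2}$. For a bounded function $a\neq0$, test the definition of $H_M$ with $w=a/(T\|a\|_\infty)$. Since $q(x)\le x^2$ for $|x|\le1$, we get
$$\int a\,d(\nu_\psi-\mu_\psi)\le2\|a\|_\infty/T .$$

Let $K=\sup_{t\le T}\|\phi_t-\psi\|_\infty$, and let $a,b$ be the end velocities of the geodesic from $\psi$ to $\phi_t$. Then $d_2(\psi,\phi_t)^2=\int b^2d\nu_{\phi_t}$. Also $H=\int q(-f)\,d\mu$ is comparable to $\|f\|_{L^2}^2$. For $t\le T$, Lemma 3.1 and (3.2) give
$$\begin{aligned}\frac12\frac d{dt}d_2(\psi,\phi_t)^2&=\int b\,d(\nu_{\phi_t}-\mu_{\phi_t})+\int b\,q(f)\,d\nu_{\phi_t}\\&\le\int a\,d(\nu_\psi-\mu_\psi)+CKH(\phi_t)\le CK\big(T^{-1}+H(\phi_t)\big).\end{aligned}$$
So $d_2(\psi,\phi_t)\le C\log T+C\sqrt K$ on $[0,T]$. By (6.3), $K\le C\log T+C\sqrt K$. Therefore $K\le C\log T$, and $Q(T)\le C\log T$.

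**Case (b), lower bound.** We make the spectral gap argument of [PSSW] quantitative.

*Step 1: comparison of metrics.* Let $\tau=\operatorname{tr}_{\omega_{\phi_s}}\omega$. The parabolic Schwarz lemma gives $(\partial_s-\Delta)\log\tau\le C_0\tau$. On $[t-1,t]$ we therefore have
$$(\partial_s-\Delta)\big((s-t+1)\log\tau-(C_0+2)\phi_s\big)\le C-\tau .$$
The maximum principle gives $\tau\le Ce^{CQ(t)}$ at time $t$. Since $\nu_{\phi_t}\le Ce^{Q(t)}\nu_0$, it follows that
$$C^{-1}e^{-CQ(t)}\omega\le\omega_{\phi_t}\le Ce^{CQ(t)}\omega. \tag{6.4}$$

*Step 2: the spectral gap.* Let $\Box=\bar\partial^*\bar\partial$ on $L^2(\mu_{\phi_t};\mathbb C)$. We recall three facts from [F].

- The nonzero eigenvalues of $\Box$ are at least $1$.
- The map $\nabla^{1,0}$ identifies $\mathcal K=\ker(\Box-1)$ with the holomorphic vector fields. The Futaki invariant of $\nabla^{1,0}v$ is proportional to $\int v\,d\nu$.
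- An eigenfunction $v$ with eigenvalue $\lambda$ satisfies $\|\bar\partial\nabla^{1,0}v\|^2=(\lambda-1)\|\nabla^{1,0}v\|^2$.

If $\lambda>1$, the field $\nabla^{1,0}v$ is orthogonal to the holomorphic fields. For the fixed metric $\omega$, the $L^2$ distance from a field $Z$ to the holomorphic fields is at most $C\|\bar\partial Z\|$. By (6.4), it follows that $\lambda-1\ge ce^{-AQ(t)}$ for some constants $c,A>0$.

Since $X$ is K-semistable, its Futaki invariant vanishes. So $1-e^{-f}=f-q(-f)$ is orthogonal to $\mathbb C\oplus\mathcal K$. The projection of $f$ to that space thus has norm at most $C\|f\|_\infty\|f\|_{L^2}$. By (2.3),
$$\|f_{\phi_t}\|_\infty\le\operatorname{osc}f_{\phi_t}\le C\sqrt{H(\phi_{t-1})}\longrightarrow0. \tag{6.5}$$
Hence, for large $t$,
$$-\dot H=\mathcal E(f,f)\ge ce^{-AQ(t)}H. \tag{6.6}$$

*Step 3: conclusion.* Since $X$ is not Kähler–Einstein, $Q$ is unbounded [PSS]. Given a large $t$, let $t'>t$ be the first time with $Q(t')=Q(t)+1$. On $[t-1,t']$ we have $Q\le Q(t)+C$. By (6.5), (6.6) and Theorem B,
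$$1\le\int_t^{t'}\operatorname{osc}f\,ds\le C\int_{t-1}^{t'-1}\sqrt{H(\phi_s)}\,ds\le Ce^{AQ(t)}\sqrt{H(\phi_{t-1})}\le Ce^{AQ(t)}\frac{\log t}t .$$
So $Q(t)\ge c\log t$ for large $t$.

Finally, (6.5) gives $Q(t)\le C+C\int_0^t\sqrt H$. If $t^2H\to0$, this would force $Q=o(\log t)$, a contradiction. ∎

## 7. Proof of Corollary D

(a) This is immediate from Theorem A.

(b) Let $g\in\mathrm{Aut}(X)$, and write $g^*\omega=\omega+i\partial\bar\partial\chi$. Then $g^*\phi_t+\chi$ solves (1.1). By Theorem A, $\operatorname{osc}(g^*\phi_t-\phi_t)$ is bounded. The two functions have the same supremum, so $g^*\psi=\psi+O(1)$. Hence $g^*\mathcal J(p\psi)=\mathcal J(p\psi)$.

(c) We follow [R]. By Theorem C and (6.1), $S_t\to\infty$. For $n/(n+1)<p<1$, (6.1) and (6.2) give
$$\log\int e^{-p(\varphi_t-S_t)}d\nu_0\ge\big(p-n(1-p)\big)S_t-C\longrightarrow\infty .$$
By Demailly–Kollár semicontinuity [DK], the integrability threshold of $\psi$ is at most $n/(n+1)$. By the openness theorem [B2], $e^{-p\psi}$ is not integrable for any $p\ge n/(n+1)$. The vanishing is Nadel's theorem applied to $-(\lfloor p\rfloor+1)K_X$, as in [PSS].

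(d) The action of $\tau_t^*$ on $H^0(X,-rK_X)$ has an eigenbasis $(s_\alpha)$ with eigenvalues $e^{t\lambda_\alpha}$, where $\lambda_\alpha\in\mathbb R$. Up to a function of time and a uniformly bounded error, the soliton solution equals
$$\tfrac1r\log\sum_\alpha e^{2t\lambda_\alpha}|s_\alpha|^2 .$$
By Theorem A, the same holds for $\phi_t$. Subtract the supremum and let $t=t_j\to\infty$. Only the terms with maximal $\lambda_\alpha$ survive. ∎
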